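\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\sfd}{\mathsf d}
\newcommand{\PP}{\mathsf P}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\ve}{\varepsilon}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Sharp isoperimetry without non-branching assumptions]{Sharp and rigid isoperimetric inequalities in $\CD(K,N)$ spaces without non-branching assumptions}
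\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the L\'evy--Gromov--Milman isoperimetric inequality in every metric probability space satisfying $\CD(K,N)$, or just $\CD^*(K,N)$, for all $K\in\R$, all $N\in(1,\infty]$ and all diameter bounds. Geodesics may branch and the Laplacian may be nonlinear. In particular the Gaussian isoperimetric inequality holds in all $\CD(K,\infty)$ spaces with $K>0$. For $K>0$ and $N<\infty$ we identify the optimal sets, and we show that almost optimal sets are close to balls, with exponent $1/(N+1)$. In essentially non-branching spaces we obtain the exponent $1/N$, which is optimal. The main tool is a two-point maximum principle that follows from displacement convexity alone.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Isoperimetry}
In this paper a metric measure space (m.m.s.) is a complete separable metric space $(X,\sfd)$, not reduced to a point, together with a Borel probability measure $\mm$ of full support. The boundary of a Borel set $E$ can be measured by its Minkowski content or by its perimeter:
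\begin{align*}
\mm^+(E)&:=\liminf_{r\downarrow0}\frac{\mm(E^r)-\mm(E)}r,\\
\PP(E)&:=\inf\Big\{\liminf_n\int\lip f_n\,d\mm:\ f_n\text{ Lipschitz},\ f_n\to\chi_E\text{ in }L^1\Big\}.
\end{align*}
Here $E^r$ is the open $r$-neighborhood of $E$ and $\lip f$ is the slope of $f$.

The L\'evy--Gromov inequality \cite{Gro} bounds these quantities from below, on a manifold with $\mathrm{Ric}\ge K>0$, by their values for spherical caps. Bakry and Ledoux \cite{BL} found its dimension-free version, whose model is Gaussian. E.~Milman \cite{Mil} determined the optimal bound $\cI_{K,N,D}(\mm(E))$ for weighted manifolds with curvature at least $K$, dimension at most $N$ and diameter at most $D$.

\subsection{Ricci curvature lower bounds and branching}
Milman's statement makes sense under the condition $\CD(K,N)$ of Lott--Villani \cite{LV} and Sturm \cite{St}, and under the weaker condition $\CD^*(K,N)$ of Bacher--Sturm \cite{BS}. Cavalletti and Mondino \cite{CM1,CM3} proved it for $N<\infty$ in \emph{essentially non-branching} spaces. Following Klartag \cite{Kl}, they partition the space into geodesics, and the additional hypothesis is what makes this possible. For $N=\infty$ and $K>0$ the inequality was proved in $\RCD(K,\infty)$ spaces by Ambrosio--Mondino \cite{AM}, and on Finsler manifolds by Ohta \cite{Oh}.

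Essential non-branching does not follow from $\CD(K,N)$ and is lost in measured Gromov--Hausdorff limits. It already fails in $(\R^2,\|\cdot\|_\infty)$, and wilder examples are given in \cite{Mag}. Without it, sharp isoperimetric inequalities are known for non-compact spaces with $K=0$, in terms of the volume growth at infinity \cite{BK,Han}. To our knowledge the L\'evy--Gromov inequality has remained open in this generality. The same is true of the sharp Sobolev inequality, as recently noted in \cite{FV}.

\subsection{Main results}
We show that the curvature-dimension condition suffices by itself. We use the convention $\CD^*(K,\infty):=\CD(K,\infty)$.

\begin{theorem}[L\'evy--Gromov--Milman in $\CD^*(K,N)$ spaces]\label{T:main}
Let $(X,\sfd,\mm)$ satisfy $\CD^*(K,N)$ with $K\in\R$ and $N\in(1,\infty]$, and let $\diam X\le D\le\infty$. Then every Borel set $E\subset X$ satisfies
\[
\mm^+(E)\ \ge\ \PP(E)\ \ge\ \cI_{K,N,D}(\mm(E)).
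\]
\end{theorem}

The bound is optimal for all values of the parameters, by \cite{Mil}. The case $N=1$, $K\ge0$ follows by letting $N\downarrow1$, since $\cI_{0,N,D}\to1/D$ on $(0,1)$. The curvature condition is the global one. It is equivalent to the local one used in \cite{CM1} when the space is essentially non-branching, but not in general \cite{Ra}.

\begin{corollary}[Sharp Sobolev inequality]\label{C:Sob}
If $(X,\sfd,\mm)$ satisfies $\CD^*(K,N)$ with $K>0$ and $N\in(2,\infty)$, then every Lipschitz function $f$ satisfies
\[
\|f\|^2_{L^{2N/(N-2)}}\le\|f\|_{L^2}^2+\frac{4(N-1)}{KN(N-2)}\int|\nabla f|^2\,d\mm .
\]
\end{corollary}

We turn to equality and almost equality when $K>0$ and $N<\infty$. Rescale so that $K=N-1$, and set
\[
V(r):=\frac{\int_0^r\sin^{N-1}}{\int_0^\pi\sin^{N-1}},\qquad r_v:=V^{-1}(v),\qquad \cI(v):=\cI_{N-1,N,\infty}(v)=V'(r_v).
\]

\begin{theorem}[Rigidity]\label{T:rigid}
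Let $(X,\sfd,\mm)$ satisfy $\CD^*(N-1,N)$ with $N\in(1,\infty)$, and let $v\in(0,1)$. Then $\inf\{\PP(E):\mm(E)=v\}=\cI(v)$ if and only if $\diam X=\pi$. A set $E$ of measure $v$ has $\PP(E)=\cI(v)$ if and only if, up to a null set, $E=B_{r_v}(x)$ for a point $x$ at distance $\pi$ from some other point.
\end{theorem}

\begin{theorem}[Quantitative rigidity]\label{T:quant}
For $N\in(1,\infty)$ and $v\in(0,1)$ there is $C=C(N,v)$ with the following property. Let $(X,\sfd,\mm)$ satisfy $\CD^*(N-1,N)$, and let $\mm(E)=v$ and $\PP(E)\le\cI(v)+\delta$ with $\delta>0$. Then:
\begin{itemize}
\item[(a)] $\pi-\diam X\le C\delta^{1/N}$, and $\mm(E\triangle B_{r_v}(x))\le C\delta^{1/(N+1)}$ for some $x\in X$;
\item[(b)] if $X$ is essentially non-branching, then $\mm(E\triangle B_{r_v}(x))\le C\delta^{1/N}$ for some $x\in X$.
\end{itemize}
The exponent in {\rm(b)} cannot be increased.
\end{theorem}

For essentially non-branching spaces, Cavalletti, Maggi and Mondino \cite{CMM} proved the diameter estimate, and the estimate on $E$ with exponent $N/(N^2+2N-1)$, which is smaller than $1/(N+1)$. They raised the question of the optimal exponent, and (b) answers it in their class of spaces. We do not know whether the exponent $1/N$ persists in branching spaces.

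\subsection{Outline of the argument}
We do not decompose $X$ into geodesics. We build a single one-dimensional comparison space out of a solution of a semilinear equation.

In Section \ref{S:max} we show that at a maximum of $u_0(x_0)+u_1(x_1)-\sfd^2(x_0,x_1)/2$ the Laplacians of $u_0$ and $u_1$ obey the inequality familiar from Riemannian geometry. Doubling of variables comes from viscosity theory \cite{CIL}. It was used to transport Laplacian bounds by Petrunin \cite{Pet} in Alexandrov spaces and by Mondino--Semola \cite{MS} in $\RCD$ spaces. We replace the maximum point by the solution of an entropy-transport problem of the type studied in \cite{LMS}, and we differentiate the entropy as in \cite{AGS,G1}. The resulting lower bound on the derivative holds along \emph{every} Wasserstein geodesic. This is why branching does no harm.

In Section \ref{S:1D} we consider a solution of $\Delta u=g(u)$ and the largest slope $p(s)$ of $u$ at level $s$. We show that $p$ is the slope of a solution of the same equation on a $\CD(K,N)$ interval of length at most $D$. This is a relative of the gradient estimates of Modica \cite{Mod}, Kr\"oger \cite{Kr} and Bakry--Qian \cite{BQ}. The passage from $N$ to $N-1$ uses a stretching along the transport direction, as in \cite[Section 4]{CM1}.

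In Section \ref{S:iso} we apply this to the Modica--Mortola approximation \cite{MM} of the perimeter and obtain Theorem \ref{T:main}. For Theorem \ref{T:quant}(a) we add a term that keeps the solution near the given set, in the spirit of \cite{CL}. A reader interested only in Theorem \ref{T:main} may take $\psi=0$ and $k=0$ throughout. Part (b) refines the localization argument of \cite{CMM} by using the orientation of the transport rays.

\section{Prerequisites}

\subsection{Geometry of metric measure spaces}
For $\mu=\rho\mm$ put
\[
\cU_0(\mu):=\int\rho\log\rho\,d\mm,\qquad \cU_{1/N}(\mu):=-N\int\rho^{1-1/N}d\mm .
\]
The condition $\CD(K,\infty)$ requires any $\mu_0,\mu_1\in\mathcal P_2(X)$ of finite entropy to be joined by a $W_2$-geodesic along which
\begin{equation}\label{E:CDinf}
\cU_0(\mu_t)\le(1-t)\cU_0(\mu_0)+t\,\cU_0(\mu_1)-\tfrac K2t(1-t)W_2^2(\mu_0,\mu_1).
\end{equation}
For $N<\infty$, let $t\mapsto\sigma_{K,N}^{(t)}(\theta)$ solve $\sigma''+K\theta^2\sigma/N=0$ with $\sigma(0)=0$ and $\sigma(1)=1$; it is set to $+\infty$ if $K\theta^2\ge N\pi^2$. The condition $\CD^*(K,N)$ requires, for any probability measures $\mu_i=\rho_i\mm$ with bounded support, a geodesic $\mu_t=\rho_t\mm$ and an optimal plan $\qq$ such that for all $t\in[0,1]$ and $N'\ge N$
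\[
\int\rho_t^{1-1/N'}d\mm\ge\int\Big[\sigma^{(1-t)}_{K,N'}(\sfd)\rho_0^{-1/N'}+\sigma^{(t)}_{K,N'}(\sfd)\rho_1^{-1/N'}\Big]d\qq .
\]
Here and below, points of $X\times X$ are written $(x_0,x_1)$, a function with index $i$ is evaluated at $x_i$, and $\sfd=\sfd(x_0,x_1)$.

We recall from \cite{St,BS} that $\CD(K,N)$ implies $\CD^*(K,N)$ and that all these spaces are length spaces. If $K>0$, then $X$ is compact when $N<\infty$, and $\mm$ has finite second moment when $N=\infty$. If $K\le0$ and $D=\infty$, the model profile vanishes and there is nothing to prove. So from now on we assume:
\[
X\text{ satisfies }\CD^*(K,N),\qquad \diam X\le D,\qquad\text{and } D<\infty\text{ or }K>0 .
\]

We shall only use measures with $\log\rho_i$ bounded. For these, \eqref{E:CDinf} holds also when $N<\infty$, by letting $N'\to\infty$. Moreover $\sigma_{K,N}^{(t)}(\theta)\ge t+\frac{K\theta^2}{6N}t(1-t^2)$, because the difference is concave in $t$ and vanishes at $0$ and $1$. Hence for $N<\infty$
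\begin{equation}\label{E:CDN}
\limsup_{t\downarrow0}\frac{\cU_{1/N}(\mu_t)-\cU_{1/N}(\mu_0)}t\le\int\Big[\Big(N-\frac{K\sfd^2}3\Big)\rho_0^{-1/N}-\Big(N+\frac{K\sfd^2}6\Big)\rho_1^{-1/N}\Big]d\qq .
\end{equation}

\subsection{Sobolev calculus}
Let $|\nabla u|$ be the minimal weak upper gradient of $u\in W^{1,2}(X)$. The following facts hold in any m.m.s.\ \cite{AGS,G2}.
\begin{itemize}
\item The functional $\int|\nabla u|^2d\mm$ is convex and lower semicontinuous in $L^2$. If $|u|\le R$, there are Lipschitz functions $u_n$ with $|u_n|\le R$, $u_n\to u$ and $\lip u_n\to|\nabla u|$ in $L^2$.
\item If $u$ is Lipschitz, then $|\nabla u|(x)\le\limsup_{y\to x}(u(y)-u(x))_+/\sfd(x,y)$ for a.e.\ $x$.
\item There is a linear differential $u\mapsto du\in L^2(T^*X)$, with $|du|=|\nabla u|$, obeying the chain and Leibniz rules. The Banach dual of $L^2(T^*X)$ is the module $L^2(TX)$ of vector fields.
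\end{itemize}
For bounded $u\in W^{1,2}$ and $g\in L^1$, we write $\Delta u=g$ if some $\mathbf b\in L^2(TX)$ satisfies
\[
du(\mathbf b)=|\mathbf b|^2=|\nabla u|^2,\qquad\int d\phi(\mathbf b)\,d\mm=-\int\phi g\,d\mm\quad\text{for all bounded }\phi\in W^{1,2}.
\]
Uniqueness of $g$ is neither claimed nor needed: the symbol $\Delta u$ always refers to the right-hand side under consideration. Using the field $\Xi'(u)\mathbf b$ one gets, for every $\Xi\in C^2(\R)$,
\begin{equation}\label{E:chain}
\Delta\,\Xi(u)=\Xi'(u)\Delta u+\Xi''(u)|\nabla u|^2 .
\end{equation}

For $\kappa>0$ and Borel $f:X\to[0,1]$, let $z=\mathcal R_\kappa f$ be the minimizer of $\int(\kappa|\nabla z|^2+(z-f)^2)\,d\mm$. By truncation $0\le z\le1$. We have $\Delta z=g$ with $g:=(z-f)/\kappa$. Indeed, minimality gives $-\int\phi g\le\|dz\|_2\|d\phi\|_2$ for all $\phi\in W^{1,2}$, and $-\int zg=\|dz\|_2^2$. By Hahn--Banach, the functional $d\phi\mapsto-\int\phi g$ is represented by a field $\mathbf b$ with $\|\mathbf b\|_2\le\|dz\|_2$. The identity $\int dz(\mathbf b)=\|dz\|_2^2$ then forces $dz(\mathbf b)=|\mathbf b|^2=|dz|^2$.

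\subsection{Perimeter}
By \cite{ADG}, $\PP$ is the lower semicontinuous envelope of $\mm^+$ under convergence in measure. In particular $\PP\le\mm^+$. The coarea formula recalled there gives, for bounded Lipschitz $u$ and bounded Borel $\omega\ge0$,
\begin{equation}\label{E:coarea}
\int\omega(u)|\nabla u|\,d\mm\ge\int_\R\omega(s)\,\PP(\{u>s\})\,ds .
\end{equation}
We call a set $A$ \emph{regular with area $\Sigma$} if $A=\{f<0\}$ for a $1$-Lipschitz function $f$ such that $r\mapsto\mm(\{f<r\})$ has derivative $\Sigma<\infty$ at $0$. If $E\neq\emptyset$ and $\mm^+(E)<\infty$, then $\int_0^R\frac d{dr}\mm(E^r)\,dr\le\mm(E^R)-\mm(E)$. So along a sequence $r\downarrow0$ the sets $E^r$ are regular, converge to $E$ in measure, and have area at most $\mm^+(E)+o(1)$. Consequently, if $\mm(E)>0$ and $\PP(E)<\infty$, there are regular sets $A_n$ with areas $\Sigma_n$ such that
\begin{equation}\label{E:regular}
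\mm(A_n\triangle E)\to0,\qquad\limsup_n\Sigma_n\le\PP(E).
\end{equation}

\subsection{The model isoperimetric profile}
For $H\in\R$, let $J_H$ solve
\[
(\log J)''+\frac{((\log J)')^2}{N-1}+K=0,\qquad J(0)=1,\quad J'(0)=H,
\]
on the maximal interval around $0$ where it is positive, and extend it by $0$. The middle term is omitted if $N=\infty$. Note that $J_H(-t)=J_{-H}(t)$, and that $J_H(t)$ is nondecreasing in $H$ for $t\ge0$.

For $D<\infty$, $\cI_{K,N,D}$ is the infimum, over $H\in\R$ and $a\in[0,D]$, of the isoperimetric profiles of $[-a,D-a]$ with probability density proportional to $J_H$. For $K>0$, $\cI_{K,N,\infty}$ is the profile of $\R$ with probability density proportional to $J_0$; in this case each $J_H$ is a multiple of a translate of $J_0$. See \cite{Mil}.

A positive locally Lipschitz function $h$ on an open interval is a \emph{$\CD(K,N)$ density} if $(\log h)''+((\log h)')^2/(N-1)+K\le0$ in the sense of distributions. By Sturm comparison,
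\begin{equation}\label{E:Sturm}
h(t_0+t)\le h(t_0)J_H(t)\quad
\begin{cases}\text{for }t\ge0,&\text{if }H\ge(\log h)'(t_0+),\\ \text{for }t\le0,&\text{if }H\le(\log h)'(t_0-).\end{cases}
\end{equation}
Each case uses the differential inequality only on the corresponding side of $t_0$.

\begin{lemma}\label{L:1D}
Let $h$ be a $\CD(K,N)$ density on $(-a,b)$, with $a+b\le D$. For all $t_0\in(-a,b)$ and $v\in(0,1)$,
\[
h(t_0)\ge\cI_{K,N,D}(v)\,\min\Big\{\frac1v\int_{t_0}^bh,\ \frac1{1-v}\int_{-a}^{t_0}h\Big\}.
\]
\end{lemma}

\begin{proof}
Assume $t_0=0$, so that $h\le h(0)J_H$ for some $H$. If $D<\infty$, choose $a'\in(0,D)$ so that $[0,D-a']$ carries the fraction $v$ of $Z:=\int_{-a'}^{D-a'}J_H$. Then $a\le a'$ or $b\le D-a'$. If $D=\infty$, choose $H'$ so that $[0,\infty)$ carries the fraction $v$ of $Z:=\int_\R J_{H'}$. Then $J_H\le J_{H'}$ on one of the two half-lines. In both cases the minimum is at most $h(0)Z$, while $\cI_{K,N,D}(v)\le1/Z$.
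\end{proof}

\section{A two-point maximum principle via optimal transportation}\label{S:max}

Let $u_0,u_1\in W^{1,2}$ satisfy
\[
|u_i|\le R,\qquad\Delta u_i=g_i,\qquad|g_i|\le C(1+|\nabla u_i|^2).
\]
Fix real-valued Borel representatives of $u_i$, $|\nabla u_i|$ and $g_i$ for which these bounds hold everywhere. In the applications we choose them so that the chain rule formulas also hold everywhere. Set
\[
\Psi(x_0,x_1):=u_0+u_1-\tfrac12\sfd^2,\qquad M:=\operatorname*{ess\,sup}_{\mm\otimes\mm}\Psi .
\]
A sequence in $X\times X$ is \emph{maximizing} if $\liminf\Psi\ge M$ along it.

\begin{theorem}\label{T:max}
{\rm(a)} There is a maximizing sequence along which $\sfd\to\theta$, $|\nabla u_i|\to\theta$ and $g_i\to a_i$ for $i=0,1$, where the real numbers $\theta,a_0,a_1$ satisfy
\[
a_0+a_1+K\theta^2\le0 .
\]
{\rm(b)} Let $N<\infty$, let $u_0,u_1$ be continuous, and let $\theta,a_0,a_1\in\R$ with $6N+K\theta^2>0$. Assume that $\sfd\to\theta$ along every maximizing sequence. For $i=0,1$, assume that $g_i\to a_i$ along every maximizing sequence on which $|\nabla u_i|\to\theta$. Then
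\[
\Big(N-\frac{K\theta^2}3-a_0\Big)\Big(N-\frac{K\theta^2}3-a_1\Big)\ge\Big(N+\frac{K\theta^2}6\Big)^2 .
\]
\end{theorem}

\begin{proof}
Let $\delta>0$ be small. Constants $C$ will not depend on $\delta$. Choose Lipschitz functions $\tilde u_i$ with $|\tilde u_i|\le R$ and
\begin{equation}\label{E:approx}
\int\Big(|\tilde u_i-u_i|(1+|\nabla u_i|^2)+\big|\lip\tilde u_i-|\nabla u_i|\big|\Big)d\mm\le e^{-1/\delta^2}.
\end{equation}
Put $\tilde\Psi:=\tilde u_0+\tilde u_1-\sfd^2/2$.

\smallskip
{\bf Step 1.} \emph{The transport problem.}
Call a pair of bounded continuous functions $(\f_0,\f_1)$ admissible if $\f_0+\f_1\le\sfd^2/2$ on $X\times X$. Among admissible pairs we minimize
\[
\int_X\big(e^{(\tilde u_0-\f_0)/\delta}+e^{(\tilde u_1-\f_1)/\delta}\big)\,d\mm .
\]
Truncating both functions at $\pm R$ preserves admissibility and does not increase the integrand. Indeed, if $\f_0(x)=c>R$ then $\f_1(x)\le-c$, and $e^{(\tilde u_0(x)-c)/\delta}+e^{(\tilde u_1(x)+c)/\delta}$ is increasing in $c\ge R$. The case $\f_1(x)>R$ is symmetric, and otherwise truncation only raises the two values.

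Next replace $\f_0$ by $\inf_{x_1}(\sfd^2/2-\f_1)$, and then $\f_1$ likewise. This raises both functions, keeps them in $[-R,R]$, and makes them $2\sqrt R$-Lipschitz. By separability, a minimizing sequence of such pairs has a pointwise convergent subsequence. So there is a minimizer $(\f_0,\f_1)$ with the same bounds.

Comparison with $(\f_0+c,\f_1-c)$ shows that the two terms have the same integral $Z$. Define probability measures
\[
\mu_i:=\rho_i\mm,\qquad\rho_i:=Z^{-1}e^{(\tilde u_i-\f_i)/\delta},\qquad\text{so that }|\log\rho_i|\le4R/\delta .
\]
Differentiating towards any admissible pair $(\f_0',\f_1')$ gives $\sum_i\int\f_i'\,d\mu_i\le\sum_i\int\f_i\,d\mu_i$. By Kantorovich duality, every $W_2$-optimal plan $\pp$ between $\mu_0$ and $\mu_1$ is therefore concentrated on $\{\f_0+\f_1=\sfd^2/2\}$. Hence, $\pp$-a.e.,
\begin{equation}\label{E:contact}
\sfd\le2\sqrt R,\qquad|\nabla\f_i|\le\sfd,\qquad Z^2\rho_0\rho_1=e^{\tilde\Psi/\delta}.
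\end{equation}
The second bound holds because $\f_0(y)-\f_0(x_0)\le\frac12\sfd^2(y,x_1)-\frac12\sfd^2(x_0,x_1)$ for all $y$, and similarly for $\f_1$.

\smallskip
{\bf Step 2.} \emph{Concentration near the maximum.}
Fix $r>0$. By admissibility, $Z^2\ge\iint e^{\tilde\Psi/\delta}d\mm\,d\mm$. Since $\tilde\Psi\to\Psi$ in measure, we get $Z^2\ge e^{(M-r)/\delta}$ for small $\delta$. Also
\[
\mu_i(\{\rho_i<e^{-r/\delta}\})\le e^{-r/\delta},\qquad\mu_i(\{|\tilde u_i-u_i|>r\})\le r^{-1}e^{4R/\delta-1/\delta^2}.
\]
By \eqref{E:contact}, for small $\delta$ every optimal plan $\pp$ satisfies
\begin{equation}\label{E:conc}
\pp(\{\Psi<M-5r\})\le3e^{-r/\delta}.
\end{equation}

\smallskip
{\bf Step 3.} \emph{The derivative of the entropy.}
Let $(\mu_t)$ be the geodesic given by the curvature condition. By \cite{Lis} it is the family of time marginals of a probability measure $\Pi$ on geodesics $\gamma$. The law $\pp$ of $(\gamma_0,\gamma_1)$ is an optimal plan.

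Let $\alpha\in\{0,1/N\}$ and write $\cU_\alpha(\rho\mm)=\int U(\rho)\,d\mm$. Convexity of $U$ gives
\[
\cU_\alpha(\mu_t)-\cU_\alpha(\mu_0)\ge\int\big[U'(\rho_0(\gamma_t))-U'(\rho_0(\gamma_0))\big]d\Pi .
\]
Now $U'(\rho_0)$ is a smooth function of the bounded Lipschitz function $\tilde u_0-\f_0$, with derivative $(1-\alpha)\rho_0^{-\alpha}/\delta$. Admissibility gives $\f_0(\gamma_t)-\f_0(\gamma_0)\le-(t-t^2/2)\sfd^2(\gamma_0,\gamma_1)$. By Fatou's lemma,
\begin{equation}\label{E:horiz}
\liminf_{t\downarrow0}\frac{\cU_\alpha(\mu_t)-\cU_\alpha(\mu_0)}t\ge\frac{1-\alpha}\delta\int\rho_0^{-\alpha}\big(\sfd^2-\sfd\,\lip\tilde u_0\big)d\pp .
\end{equation}
On the other hand, put $\hat\rho:=Z^{-1}e^{(u_0-\f_0)/\delta}$ and test the equation $\Delta u_0=g_0$ with $\hat\rho^{1-\alpha}$:
\begin{equation}\label{E:vert}
\int\hat\rho^{1-\alpha}g_0\,d\mm\le\frac{1-\alpha}\delta\int\hat\rho^{1-\alpha}\big(|\nabla\f_0||\nabla u_0|-|\nabla u_0|^2\big)d\mm .
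\end{equation}
By \eqref{E:approx} we may replace $\lip\tilde u_0$ by $|\nabla u_0|$ in \eqref{E:horiz}, and $\hat\rho$ by $\rho_0$ in \eqref{E:vert}, with total error at most $e^{C/\delta-1/\delta^2}$. Using $|\nabla\f_0|\le\sfd$ and combining the two inequalities, we obtain
\begin{equation}\label{E:key}
\liminf_{t\downarrow0}\frac{\cU_\alpha(\mu_t)-\cU_\alpha(\mu_0)}t\ge\int\rho_0^{-\alpha}Q_0\,d\pp-e^{C/\delta-1/\delta^2},
\end{equation}
where
\[
Q_i:=g_i+\frac{1-\alpha}\delta\big(\sfd-|\nabla u_i|\big)^2 .
\]
The same holds with index $1$ for the reversed geodesic. On $\{\sfd\le2\sqrt R\}$, the growth bound on $g_i$ gives for small $\delta$
\begin{equation}\label{E:Q}
Q_i\ge-C+\frac{1-\alpha}{2\delta}\big(\sfd-|\nabla u_i|\big)^2 .
\end{equation}

\smallskip
{\bf Step 4.} \emph{Proof of {\rm(a)}.}
Take $\alpha=0$. Applying \eqref{E:key} at both ends of the geodesic and using \eqref{E:CDinf}, we find $\int(Q_0+Q_1+K\sfd^2)\,d\pp\le o(1)$ as $\delta\to0$. The integrand is bounded below uniformly in $\delta$. By \eqref{E:conc}, for each $r>0$ and all small $\delta$ there is thus a point at which
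\[
\sfd\le2\sqrt R,\qquad\Psi\ge M-5r,\qquad Q_0+Q_1+K\sfd^2\le r .
\]
Let $r,\delta\to0$. By \eqref{E:Q}, $\sfd-|\nabla u_i|\to0$ along these points. Since $g_i\le Q_i$, a subsequence has the required properties.

\smallskip
{\bf Step 5.} \emph{Proof of {\rm(b)}.}
Take $\alpha=1/N$, and put $S_i:=\int\rho_i^{1-\alpha}d\mm$ and $S:=S_0+S_1$. By continuity, $\Psi\le M$ everywhere. So for each $r>0$ and small $\delta$, Step 2 and \eqref{E:contact} give $\rho_0\rho_1\le e^{3r/\delta}$ on a set of $\pp$-measure at least $1/2$. Since $S\ge2\int(\rho_0\rho_1)^{-\alpha/2}d\pp$ and $r$ is arbitrary,
\[
\liminf_{\delta\to0}\ \delta\log S\ge0 .
\]
In particular the error term in \eqref{E:key} is $o(S)$.

Let $B_r:=\{\Psi<M-5r\}$. Since $\int\rho_i^{-1}d\pp=1$, H\"older's inequality and \eqref{E:conc} give
\[
\int_{B_r}\rho_i^{-\alpha}d\pp\le\pp(B_r)^{1-\alpha}=o(S).
\]
The same holds for the plan $\qq$ in \eqref{E:CDN}.

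Given $r'>0$, for $r$ and $\delta$ small we have $|\sfd-\theta|\le r'$ and $Q_i\ge a_i-r'$ on $\{\sfd\le2\sqrt R\}\setminus B_r$. The first bound is the hypothesis on $\sfd$. If the second failed, then by \eqref{E:Q} we would find a maximizing sequence with $|\nabla u_i|\to\theta$ and $g_i<a_i-r'$, which is excluded.

Pass to a sequence $\delta\to0$ along which $S_i/S\to\lambda_i$. Dividing \eqref{E:CDN} and \eqref{E:key} by $S$, and then letting $r'\to0$, we get
\[
\Big(N+\frac{K\theta^2}6\Big)\lambda_1\le\Big(N-\frac{K\theta^2}3-a_0\Big)\lambda_0,
\]
and the same with the indices exchanged. Since $\lambda_0+\lambda_1=1$, neither $\lambda_i$ vanishes. Multiplying the two inequalities proves (b).
\end{proof}

The first consequence is a Lipschitz estimate for the resolvent. What matters below is that it is sublinear in $\Lip f$.

\begin{corollary}\label{C:res}
If $f:X\to[0,1]$ is Lipschitz, then $\mathcal R_\kappa f$ has a representative with Lipschitz constant at most $C(K,\kappa)(1+\Lip f)^{1/2}$.
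\end{corollary}

\begin{proof}
Let $z:=\mathcal R_\kappa f$ and $w:=\int_0^z(4-s^2)^{-1}ds$. By \eqref{E:chain},
\[
\Delta w=\frac{z-f}{\kappa(4-z^2)}+2z|\nabla w|^2 .
\]
For $(z,f)\in[0,1]^2$, the fraction has $z$-derivative at least $3/(16\kappa)$ and is $1/(3\kappa)$-Lipschitz in $f$.

For $t>0$, apply Theorem \ref{T:max}(a) to $u_0=-tw$ and $u_1=tw$, and suppose that $M>0$. Write $\theta=tq$. Along a subsequence, $|\nabla w|\to q$ at both points and $w(x_1)-w(x_0)\to\ell\ge M/t$. Hence $\liminf(z(x_1)-z(x_0))\ge3\ell$, and the theorem gives
\[
\frac{9\ell}{16\kappa}-\frac{tq\Lip f}{3\kappa}+6\ell q^2+Ktq^2\le0 .
\]
Therefore $\ell\le tL^2/2$, with $L^2:=C(K,\kappa)(1+\Lip f)$. In all cases, then, $M\le t^2L^2/2$.

Optimizing over rational $t$, we get $w(x_1)-w(x_0)\le L\sfd(x_0,x_1)$ for a.e.\ pair. So $y\mapsto\operatorname{ess\,inf}_x(w(x)+L\sfd(x,y))$ is an $L$-Lipschitz representative of $w$, and $z$ has a $4L$-Lipschitz one.
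\end{proof}

\section{Semilinear equations and curved one-dimensional densities}\label{S:1D}

Throughout this section $u:X\to[0,1]$ is a Lipschitz solution of
\begin{equation}\label{E:PDE}
\Delta u=g(u)+\psi\,k(u).
\end{equation}
Here $g,k\in C^1(\R)$ are bounded with bounded derivatives, and $\psi:X\to\R$ is bounded and Lipschitz. With the convention $\sup\emptyset=0$, define
\[
p(s):=\lim_{r\downarrow0}\ \sup\Big\{\frac{|u(x)-u(y)|}{\sfd(x,y)}:\ x\ne y,\ |u(x)-s|<r,\ |u(y)-s|<r\Big\}.
\]
The function $p$ is bounded and upper semicontinuous on $\R$. It vanishes outside $[\inf u,\sup u]$, and $|\nabla u|\le\lip u\le p(u)$.

\begin{proposition}\label{P:visc}
Let $\bar p$ be $C^2$ near $\bar s$, with $\bar p\ge p$ there and $\bar p(\bar s)=p(\bar s)>0$. Put $T:=g/\bar p-\bar p'$. Then, at $\bar s$,
\begin{equation}\label{E:visc1}
\bar p\,T'+K\le\|\psi\|_\infty\,\bar p\,\big|(k/\bar p)'\big|+\Lip(\psi)\,|k|/\bar p .
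\end{equation}
If $k$ vanishes near $\bar s$, then moreover, at $\bar s$,
\begin{equation}\label{E:visc2}
\bar p\,T'+\frac{T^2}{N-1}+K\le0 .
\end{equation}
\end{proposition}

\begin{proof}
For \eqref{E:visc1} we take $\lambda:=0$. For \eqref{E:visc2} we may assume $N<\infty$, and we take $\lambda:=T(\bar s)/(N-1)$.

\smallskip
{\bf Step 1.} \emph{Normalization.}
Adding $(s-\bar s)^4$ to $\bar p$, we may assume that $\bar p>p$ in a punctured neighborhood of $\bar s$. Let $0\le\chi\le1$ be a smooth cutoff, equal to $1$ near $\bar s$, with small support. Set
\[
\Xi(s):=\int_{\bar s}^s\chi/\bar p,\qquad w:=\Xi(u).
\]
We take the support so small that $|\lambda w|\le1/2$. The function $\Xi'p$ is upper semicontinuous, compactly supported, and at most $1$, with equality only at $\bar s$. Since $\lip w\le(\Xi'p)(u)$ and $X$ is a length space, $w$ is $1$-Lipschitz. Moreover, for each $c>0$ the slope of $w$ on $\{|w|\ge c\}$ is bounded away from $1$. Considering subarcs of almost minimizing curves on which $w$ stays between its endpoint values, we deduce that
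\begin{equation}\label{E:loc}
w(y_j)-w(x_j)\to0\ \text{ and }\ \frac{w(y_j)-w(x_j)}{\sfd(x_j,y_j)}\to1\quad\Longrightarrow\quad w(x_j)\to0 .
\end{equation}
By the definition of $p(\bar s)$, a sequence of pairs with these three properties exists. Fix one. From now on $t$ runs through the values $\sfd(x_j,y_j)\to0$.

Where $|w|$ is small, \eqref{E:chain} gives
\[
\Delta w=\mathcal A(w)+\mathcal B(w)|\nabla w|^2+\psi\,\mathcal C(w).
\]
Here $\mathcal A,\mathcal B,\mathcal C$ are the $C^1$ functions $g/\bar p$, $-\bar p'$, $k/\bar p$ composed with $\Xi^{-1}$. In particular $(\mathcal A+\mathcal B)(0)=T(\bar s)$ and $(\mathcal A+\mathcal B)'(0)=(\bar pT')(\bar s)$.

\smallskip
{\bf Step 2.} \emph{Test functions.}
Put $\beta:=1+\lambda t$ and
\[
\Phi_0(s):=-ts-\frac{\lambda t}2s^2,\qquad\Phi_1(s):=\frac1\beta\Big(ts+\frac{\lambda t}2s^2-\frac{t^2}2\Big).
\]
Writing $w_i=w(x_i)$, we have the identity
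\[
\Phi_0(w_0)+\Phi_1(w_1)-\frac{\sfd^2}2=-\frac{\sfd^2-(w_1-w_0)^2}2-\frac{(w_1-\beta w_0-t)^2}{2\beta}.
\]
Both terms on the right are nonpositive. Evaluation at $(x_j,y_j)$ shows that the supremum of their sum is $o(t^2)$. For fixed $t$, let $(s_0,s_1,\theta)$ be a limit of $(w_0,w_1,\sfd)$ along a sequence approaching this supremum. Then, as $t\to0$,
\[
s_1-s_0=ct+o(t),\qquad\theta=ct+o(t),\qquad\text{where }c:=1+\lambda s_0\in[\tfrac12,\tfrac32].
\]
By \eqref{E:loc}, $s_0\to0$. Hence $s_1\to0$ and $c\to1$. Since $1+\lambda s_1=\beta c+o(t)$, we also have
\[
\Phi_0'(s_0)=-ct,\qquad\Phi_1'(s_1)=ct+o(t^2).
\]
Thus the numbers $q_i:=\theta/|\Phi_i'(s_i)|$ satisfy $q_0\to1$ and $q_1=q_0+o(t)$.

\smallskip
{\bf Step 3.} \emph{Conclusion.}
For fixed small $t$ we apply Theorem \ref{T:max} to $u_i:=\Phi_i(w)-(w-s_i)^4$. The supremum is unchanged, and now $(w_0,w_1,\sfd)\to(s_0,s_1,\theta)$ along every maximizing sequence. If moreover $|\nabla u_i|\to\theta$, then $|\nabla w|(x_i)\to q_i$. If also $\psi(x_i)\to\psi_i$, then $\Delta u_i$ tends to
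\[
a_i=\Phi_i'(s_i)\big[\mathcal A(s_i)+\mathcal B(s_i)q_i^2+\psi_i\,\mathcal C(s_i)\big]+\Phi_i''\,q_i^2 .
\]
By Step 2, with $T$ and $\bar pT'$ evaluated at $\bar s$,
\begin{equation}\label{E:sum}
a_0+a_1=t^2(\bar pT'-\lambda^2)+ct\big[\psi_1\mathcal C(s_1)-\psi_0\mathcal C(s_0)\big]+o(t^2).
\end{equation}
Take $\lambda=0$ and a subsequence of the sequence from Theorem \ref{T:max}(a) along which $\psi(x_0)$ and $\psi(x_1)$ converge. Since $|\psi_1-\psi_0|\le\theta\Lip\psi$, dividing by $t^2$ gives \eqref{E:visc1}.

If $k$ vanishes near $\bar s$, the numbers $a_i$ do not depend on the sequence, so Theorem \ref{T:max}(b) applies. Since $a_i=O(t)$, it gives
\[
a_0+a_1-\frac{a_0a_1}N+K\theta^2\le o(t^2).
\]
Now $a_0a_1=-t^2(T+\lambda)^2+o(t^2)$. By \eqref{E:sum}, therefore, $\bar pT'-\lambda^2+(T+\lambda)^2/N+K\le0$. With $\lambda=T/(N-1)$ this is \eqref{E:visc2}.
\end{proof}

\begin{lemma}\label{L:reg}
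Let $\Lambda_0:=1+|K|+\|g\|_\infty+(\|\psi\|_\infty+\Lip\psi)\|k\|_{C^1}$. Then $p^2$ is $200\Lambda_0$-Lipschitz on $\R$. On $\{p>0\}$ the function $T:=g/p-p'$ has locally bounded variation, and the singular part of $T'$ is nonpositive. The conclusions of Proposition \ref{P:visc} hold a.e.\ on $\{p>0\}$ with $p$ in place of $\bar p$.
\end{lemma}

\begin{proof}
Let $\Lambda:=100\Lambda_0$. Fix $s_1\in[-1,2]$ and put $\omega(s):=\Lambda(|s-s_1|-|s-s_1|^2/8)$. We claim that
\[
p^2(s)\le p^2(s_1)+2\int_{s_1}^sg+\omega(s)\qquad\text{for }s\in[0,1].
\]
Otherwise, adding a positive constant to the right-hand side gives a function $\bar p^2$, positive on $[0,1]$, which touches $p^2$ from above at some $\bar s\in[0,1]\setminus\{s_1\}$. Since $p=0$ outside $[0,1]$, it lies above $p^2$ in a full neighborhood of $\bar s$. At $\bar s$ we have $\Lambda/2\le|\omega'|\le\Lambda$. The function $T$ of Proposition \ref{P:visc} equals $-\omega'/(2\bar p)$, so
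\[
\bar pT'=\frac\Lambda8+\frac{\omega'(2g+\omega')}{4\bar p^2}\ge\frac\Lambda8+\frac{\Lambda^2}{32\,\bar p^2}.
\]
But \eqref{E:visc1} gives $\bar pT'\le\Lambda_0+(\Lambda_0\Lambda+\Lambda_0^2)/\bar p^2$. This contradiction proves the claim, and with it the Lipschitz bound.

On a compact subinterval of $\{p>0\}$, every $C^2$ function $\bar p$ touching $p$ from above therefore has $|\bar p'|\le C$ at the contact point. By \eqref{E:visc1} it also has $\bar p''\ge-C$ there. Thus $p$ is locally semiconvex on $\{p>0\}$, which gives the assertions on $T'$. At points where $p$ is twice differentiable, apply Proposition \ref{P:visc} to the Taylor polynomial plus $r(s-\bar s)^2$, and let $r\downarrow0$.
\end{proof}

The next theorem takes the place of localization. Set
\[
s_-:=\inf u,\qquad s_+:=\sup u,\qquad\nu:=u_\sharp\mm,\qquad F(s):=\int_{\{u\le s\}}\Delta u\,d\mm .
\]
Testing \eqref{E:PDE} with functions of $u$ gives $\int\Delta u\,d\mm=0$ and, as measures on $\R$,
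\begin{equation}\label{E:flux}
F(s)\,ds=u_\sharp(|\nabla u|^2\mm)\le p^2\,\nu .
\end{equation}

\begin{theorem}\label{T:needle}
Assume that $s_-<1/8$, $s_+>1/2$, that $k$ is supported in $[1/8,3/8]$, and that
\[
g(0)=g(1)=0,\qquad g>\|\psi\|_\infty|k|\ \text{ on }(0,\tfrac12),\qquad g<0\ \text{ on }(\tfrac12,1).
\]
Then $p>0$ on $(s_-,s_+)$. Let $\tau(s):=\int_{1/2}^s1/p$, write $(-a,b):=\tau((s_-,s_+))$, and define $h:(-a,b)\to(0,\infty)$ by
\[
h(\tau(s)):=\frac{F_0(s)}{p(s)},\qquad F_0(s):=F(\tfrac12)\exp\int_{1/2}^s\frac g{p^2}.
\]
The following hold.
\begin{enumerate}
\item If $s,s'\in(s_-,s_+)$ and $u(x)\le s<s'\le u(y)$, then $\sfd(x,y)\ge\tau(s')-\tau(s)$. In particular $a+b\le D$.
\item We have $(\log h)'\circ\tau=T$. The function $h$ is a $\CD(K,N)$ density on every open interval on which $k\circ\tau^{-1}=0$.
\item We have $F(\frac12)^2=2\int_{1/2}^{s_+}|g(s)|\,h(\tau(s))^2\,ds$.
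\item If $s\in(\frac12,s_+)$ and $|g|$ is nonincreasing on $[s,1]$, then $\mm(\{u>s\})\le\int_{\tau(s)}^bh$.
\item If $g$ is nondecreasing on $[0,\frac18]$, then $\mm(\{u<\frac18\})\le e^\vartheta\int_{-a}^{\tau(1/8)}h$, where $\vartheta:=\|\psi\|_\infty\int_{1/8}^{3/8}|k|/p^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
{\bf Step 1.} \emph{The density.}
The function $F$ is nondecreasing up to $1/2$, nonincreasing afterwards, and continuous at $1/2$. It is positive on $(s_-,s_+)$, because $X$ is connected and $\mm$ has full support. By \eqref{E:flux}, $1/p^2$ is then locally integrable on $(s_-,s_+)$. Since $p^2$ is Lipschitz, $p$ cannot vanish there.

Any rectifiable curve from $x$ to $y$ has a subarc on which $u$ runs from $s$ to $s'$ within $[s,s']$. On this subarc $\tau(u)$ has slope at most $1$, which gives (1). Direct differentiation gives $(\log h)'\circ\tau=g/p-p'$. So (2) follows from Lemma \ref{L:reg}.

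\smallskip
{\bf Step 2.} \emph{The endpoints.}
On $(0,b)$ we have $(\log h)''\le-K$, and either $b<\infty$ or $K>0$. Hence $h(t')\le Ch(t)$ for $0\le t\le t'<b$. As $s\to s_+$ we have $p(s)\to0$, so $F_0(s)=p(s)h(\tau(s))\to0$. Now
\[
(F_0^2)'=2g\,(h\circ\tau)^2,\qquad F_0'=g\,(h\circ\tau)\,\tau' .
\]
The first identity gives (3). With $\nu_0:=(\tau^{-1})_\sharp(h\,dt)$, the second gives
\begin{equation}\label{E:F0}
F_0(s)=\int_{(s,s_+)}|g|\,d\nu_0\qquad\text{for }s\in[\tfrac12,s_+).
\end{equation}

We claim that $u<1$ everywhere. If $u(x)=1$ for some $x$, then $s_+=1$, and $b<\infty$ by (1). Since $|g(s)|\le C(1-s)$, \eqref{E:F0} gives $p(s)h(\tau(s))\le C(1-s)h(\tau(s))$. But then $b=\int_{1/2}^11/p=\infty$, a contradiction.

The same arguments apply to the left of $1/8$. They give $u>0$ everywhere, and $F_0(s)=\int_{(s_-,s)}g\,d\nu_0$ for $s\in(s_-,1/8]$.

\smallskip
{\bf Step 3.} \emph{Comparison of masses.}
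On $(\frac12,s_+)$, \eqref{E:flux} gives $dF=g\,d\nu\le gFp^{-2}ds$. So $F/F_0$ is nonincreasing there, and $F\le F_0$. By \eqref{E:F0} this means that
\[
\int_{(s',1)}|g|\,d\nu\le\int_{(s',1)}|g|\,d\nu_0\qquad\text{for all }s'\in(\tfrac12,1).
\]
If $1/|g|$ is nondecreasing on $(s,1)$, the layer-cake formula yields $\nu((s,1))\le\nu_0((s,1))$. Since $u<1$, this is (4).

On $(s_-,\frac12)$ we have $dF\ge(g-\|\psi\|_\infty|k|)Fp^{-2}ds$. Hence $F\le e^\vartheta F_0$ there, and (5) follows in the same way.
\end{proof}

\section{Sharp and rigid isoperimetric inequalities}\label{S:iso}

\subsection{Diffuse interfaces}
Write $\underline s:=\min\{s,1-s\}$ and let $\ve\in(0,1/8)$. Choose a smooth nonincreasing function $\zeta$ with $\zeta(1-s)=-\zeta(s)$, with $\zeta=1$ on $[0,\frac12-\ve]$, and with $\zeta>0$ on $[0,\frac12)$. Define $W\in C^2([0,1])$ by $W(0)=0$ and $W'(s)=\underline s\,\zeta(s)$. Then
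\begin{equation}\label{E:W}
\underline s\,|W'(s)|\le2W(s)\le\underline s^2,\qquad W(s)\ge\underline s^2/8 .
\end{equation}
The first two inequalities are equalities when $|s-\frac12|\ge\ve$. Fix also a smooth nondecreasing function $\Theta$, independent of $\ve$, equal to $0$ on $(-\infty,\frac18]$ and to $1$ on $[\frac38,\infty)$. Set
\[
\cE(u):=\int\Big(\frac\ve2|\nabla u|^2+\frac{W(u)}\ve\Big)d\mm .
\]

\begin{proposition}\label{P:AC}
Let $A$ be regular with area $\Sigma$ and $0<\mm(A)<1$, and let $\psi$ be bounded and Lipschitz. For every small $\ve$ there is a Lipschitz solution $u:X\to[0,1]$ of \eqref{E:PDE} with
\[
g=\ve^{-2}(W'+\lambda\Theta')\ \text{ on }[0,1],\qquad k=\ve^{-1}\Theta',\qquad|\lambda|\le\sqrt\ve,
\]
such that, as $\ve\to0$,
\begin{gather}
\cE(u)+\int\psi\,(\Theta(u)-\chi_A)\,d\mm\le\Sigma/4+o(1),\label{E:AC1}\\
\nu\rightharpoonup(1-\mm(A))\,\delta_0+\mm(A)\,\delta_1,\label{E:AC2}\\
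\ve F(\tfrac12)\le2\cE(u)+o(1).\label{E:AC3}
\end{gather}
In particular, Theorem \ref{T:needle} applies to $u$ for small $\ve$.
\end{proposition}

We extend $g$ to $\R$ as a $C^1$ function with $\|g\|_\infty\le\ve^{-2}$.

\begin{proof}
{\bf Step 1.} \emph{A competitor.}
On $[0,1]$-valued functions consider
\[
\widehat\cE(u):=\cE(u)+\int\psi\,(\Theta(u)-\chi_A)\,d\mm+\frac1{2\sqrt\ve}\Big(\int\Theta(u)\,d\mm-\mm(A)\Big)^2 .
\]
Write $A=\{f<0\}$ as in the definition of a regular set. Let $\phi(t):=\frac12\int_{-\infty}^te^{-|r|}dr$, so that $\phi'=\underline\phi$, and put $u^0:=\phi(-f/\ve)$. Since $\mm(\{|f|<r\})=2\Sigma r+o(r)$, we have $\|\Theta(u^0)-\chi_A\|_{L^1}=O(\ve)$ and
\[
\cE(u^0)\le\frac1{4\ve}\int e^{-2|f|/\ve}\,d\mm\longrightarrow\frac\Sigma4 .
\]
Thus $\widehat\cE(u^0)\le\Sigma/4+o(1)$.

\smallskip
{\bf Step 2.} \emph{A Lipschitz critical point.}
Fix $\ve$ and write $\widehat\cE(u)=\frac\ve2\int|\nabla u|^2d\mm+\cN(u)$. The $L^2$-gradient of $\cN$ is
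\[
\cN'(u)=\ve^{-1}\big(W'(u)+\lambda\Theta'(u)\big)+\psi\,\Theta'(u),\qquad\lambda=\sqrt\ve\Big(\int\Theta(u)\,d\mm-\mm(A)\Big).
\]
It satisfies $|\cN'(u)|\le C\underline u$. So for $\Lambda$ large and all $[0,1]$-valued $u$ and $z$, the function $f_u:=u-\cN'(u)/\Lambda$ takes values in $[0,1]$, and
\[
\cN(z)\le\cN(u)+\int\cN'(u)(z-u)\,d\mm+\frac\Lambda4\|z-u\|_{L^2}^2 .
\]
The function $Su:=\mathcal R_{\ve/\Lambda}f_u$ minimizes
\[
z\mapsto\int\Big(\frac\ve2|\nabla z|^2+\cN'(u)(z-u)+\frac\Lambda2(z-u)^2\Big)d\mm .
\]
Comparing with $z=u$, we get
\begin{equation}\label{E:descent}
\widehat\cE(Su)\le\widehat\cE(u)-\frac\Lambda4\|Su-u\|_{L^2}^2 .
\end{equation}

Let $\mathcal K_L$ be the set of $L$-Lipschitz functions $X\to[0,1]$. It is compact in $L^2$, since every sequence in it has a pointwise convergent subsequence. We have $\Lip f_u\le C(1+\Lip u)$, so Corollary \ref{C:res} shows that $S(\mathcal K_L)\subset\mathcal K_L$ for $L$ large. We take $L$ so large that also $u^0\in\mathcal K_L$.

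Let $u$ minimize $\widehat\cE$ on $\mathcal K_L$. By \eqref{E:descent}, $Su=u$. Hence $\ve\Delta u=\cN'(u)$, which is the required equation.

\smallskip
{\bf Step 3.} \emph{Asymptotics.}
The inequality $\widehat\cE(u)\le\widehat\cE(u^0)$ gives \eqref{E:AC1}. It also gives $\int\underline u^2\,d\mm=O(\ve)$ and $\int\Theta(u)\,d\mm\to\mm(A)$, and these imply \eqref{E:AC2}.

For small $\ve$ we have $(\frac12-u)\Delta u\ge0$. Hence $F(\frac12)=\frac12\int|\Delta u|\,d\mm$. Testing the equation with $u-\frac12$ gives $\int|\nabla u|^2d\mm=\int|u-\frac12|\,|\Delta u|\,d\mm$. Since $|u-\frac12|+\underline u=\frac12$, we obtain from \eqref{E:W}
\[
F(\tfrac12)=\int\big(|\nabla u|^2+\underline u\,|\Delta u|\big)d\mm\le\int\Big(|\nabla u|^2+(1+o(1))\frac{2W(u)}{\ve^2}\Big)d\mm .
\]
This proves \eqref{E:AC3}.
\end{proof}

\subsection{Sharp lower bounds for the isoperimetric profile}

\begin{proof}[Proof of Theorem \ref{T:main}]
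We may assume that $v:=\mm(E)\in(0,1)$ and $\PP(E)<\infty$. By \eqref{E:regular}, it suffices to show that every regular set $A$ with $0<\mm(A)<1$ has area
\[
\Sigma\ge I_A:=\cI_{K,N,D}(v)\min\Big\{\frac{\mm(A)}v,\frac{1-\mm(A)}{1-v}\Big\}.
\]
Apply Proposition \ref{P:AC} with $\psi=0$. Then $u$ solves \eqref{E:PDE} also with $k=0$. So Theorem \ref{T:needle} provides a $\CD(K,N)$ density $h$ on an interval $(-a,b)$ of length at most $D$.

Fix $s\in(\frac12,1)$. For small $\ve$ we have $s<s_+$ and $|g(r)|=(1-r)/\ve^2$ on $[s,1]$. Parts (4) and (5) of Theorem \ref{T:needle}, together with \eqref{E:AC2}, give
\[
\int_{\tau(s)}^bh\ge\mm(A)-o(1),\qquad\int_{-a}^{\tau(s)}h\ge1-\mm(A)-o(1).
\]
By Lemma \ref{L:1D}, $\liminf_{\ve\to0}h(\tau(s))\ge I_A$. Now \eqref{E:AC1}, \eqref{E:AC3}, Theorem \ref{T:needle}(3) and Fatou's lemma yield
\[
\frac{\Sigma^2}4\ge\liminf_{\ve\to0}\ve^2F(\tfrac12)^2\ge2I_A^2\int_{1/2}^1(1-s)\,ds=\frac{I_A^2}4 .\qedhere
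\]
\end{proof}

For the rest of the paper $N<\infty$ and $K=N-1$.

\begin{proof}[Proof of Corollary \ref{C:Sob}]
By scaling it is enough to treat $K=N-1$. Let $f^*$ be the nonincreasing function on $(0,\pi)$ whose law under $dV$ is $f_\sharp\mm$. For $r<r'$, the set $\Omega:=\{f^*(r')<f<f^*(r)\}$ has measure at most $V(r')-V(r)$. By Theorem \ref{T:main} and \eqref{E:coarea},
\[
\big(f^*(r)-f^*(r')\big)\min_{[r,r']}V'\le\int_\Omega|\nabla f|\,d\mm\le\Big((V(r')-V(r))\int_\Omega|\nabla f|^2d\mm\Big)^{1/2}.
\]
Thus $f^*$ is Lipschitz. Summing over fine partitions gives $\int|(f^*)'|^2dV\le\int|\nabla f|^2d\mm$. It remains to apply to $f^*$ the same Sobolev inequality on the non-branching space $([0,\pi],|\cdot|,dV)$, where it is known \cite{CM2}.
\end{proof}

For a.e.\ $r$, Theorem \ref{T:main} gives $\frac d{dr}\mm(B_r(x))\ge\cI(\mm(B_r(x)))$. Integrating, we obtain
\begin{equation}\label{E:BG}
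\mm(B_r(x))\ge V(r)\qquad\text{for all }x\in X,\ r\in(0,\pi].
\end{equation}
In particular $\diam X\le\pi$.

\subsection{Rigidity and almost rigidity}
From now on $C$ and $c$ denote positive constants depending only on $N$ and $v$. In Theorem \ref{T:quant} we may assume that $\delta$ is small in terms of $N$ and $v$.

\begin{proof}[Proof of Theorem \ref{T:quant}(a)]
Let $\eta\in[\delta,\delta^{N/(N+1)}]$. We shall find $x,y\in X$ with
\begin{equation}\label{E:goal}
\sfd(x,y)\ge\pi-C\eta^{1/N},\qquad\mm(E\triangle B_{r_v}(x))\le C\big(\eta^{1/N}+\delta/\eta\big).
\end{equation}
The two extreme values of $\eta$ then give the two claims.

\smallskip
{\bf Step 1.} \emph{Staying close to $E$.}
Choose a regular set $A$ with $\mm(A\triangle E)\le\delta$ and area $\Sigma\le\cI(v)+2\delta$. Choose a Lipschitz function $\psi$ with $|\psi|\le\eta$ and $\|\psi-\eta(1-2\chi_A)\|_{L^1}\le\delta$. Let $u$ be given by Proposition \ref{P:AC}. Throughout, $\ve$ is taken sufficiently small in terms of all these data. By \eqref{E:AC1},
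\[
\cE(u)+\eta\,\|\Theta(u)-\chi_A\|_{L^1}\le\cI(v)/4+C\delta .
\]
On the other hand, \eqref{E:coarea}, Theorem \ref{T:main} and \eqref{E:AC2} give
\[
\cE(u)\ge\int\sqrt{2W(u)}\,|\nabla u|\,d\mm\ge\int_0^1\sqrt{2W(s)}\;\cI\big(\mm(\{u>s\})\big)\,ds\longrightarrow\frac{\cI(\mm(A))}4 .
\]
Recalling \eqref{E:AC3}, we conclude that
\begin{equation}\label{E:close}
\|\Theta(u)-\chi_A\|_{L^1}\le C\delta/\eta,\qquad2\ve F(\tfrac12)\le\cI(v)+C\delta .
\end{equation}

\smallskip
{\bf Step 2.} \emph{The effect of $\psi$.}
By Lemma \ref{L:reg}, $\ve^2p^2$ is $C$-Lipschitz. In particular $|\nabla u|\le C/\ve$.

Fix $\sigma\in(0,\frac18]$. By \eqref{E:coarea}, Theorem \ref{T:main} and \eqref{E:AC2}, the sets $\{\sigma/2<u<\sigma\}$ and $\{\sigma/2<1-u<\sigma\}$ have measure at least $c_\sigma\ve$. Hence $F\ge c_\sigma/\ve$ at $\sigma$ and at $1-\sigma$, and so on all of $[\sigma,1-\sigma]$. The energy bound gives $\nu([\sigma,1-\sigma])\le C_\sigma\ve$. By \eqref{E:flux}, it follows that $\int_\sigma^{1-\sigma}(\ve p)^{-2}\le C_\sigma$. Together with the Lipschitz bound this yields
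\begin{equation}\label{E:lower}
\ve p\ge c_\sigma\quad\text{on }[\sigma,1-\sigma],
\end{equation}
where $c_\sigma>0$ depends only on $N$, $v$ and $\sigma$.

Taking $\sigma=1/8$, we see that $k/p=\Theta'/(\ve p)$ is $C$-Lipschitz and that $|k|/p^2\le C\ve$. Thus $\vartheta\le C\ve$. Moreover Lemma \ref{L:reg} and \eqref{E:visc1} give $T'\le C\eta$ in the sense of distributions on $(s_-,s_+)$.

\smallskip
{\bf Step 3.} \emph{The comparison interval is long.}
By Theorem \ref{T:needle}(3) and \eqref{E:close}, there is $s_*\in(\frac12+\ve,1-\delta)$ such that $t_*:=\tau(s_*)$ satisfies $h(t_*)\le\cI(v)+C\delta$. By \eqref{E:AC2},
\[
|\mm(\{u>s_*\})-v|\le2\delta,\qquad\mm(\{u<\tfrac18\})\ge1-v-2\delta .
\]
Put $H:=T(s_*+)$ and $R(H,\ell):=\int_0^\ell J_H$. By Theorem \ref{T:needle}(4) and \eqref{E:Sturm},
\begin{equation}\label{E:HK1}
R(H,\,b-t_*)\ge\frac v{\cI(v)}-C\delta .
\end{equation}
Since $J_H(t)\le e^{Ht}$, this forces $H\ge-C$.

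Let $t_1:=\tau(\frac18)$. By \eqref{E:lower} with $\sigma=\delta$, we have $t_*-t_1\to0$ as $\ve\to0$. By Step 2, $(\log h)'\ge H-C\eta\geq -C$ on $(-a,t_*)$. Hence $h(t_1)\le\cI(v)+C\delta$. Now Theorem \ref{T:needle}(5) and \eqref{E:Sturm} give
\begin{equation}\label{E:HK2}
R(-H+C\eta,\ a+t_1)\ge\frac{1-v}{\cI(v)}-C\delta .
\end{equation}

For $r\in(0,\pi)$ set $H_r:=-(N-1)\cot r$. Then $J_{H_r}(t)=(\sin(r-t)/\sin r)^{N-1}$ for $0\le t\le r$, so
\begin{equation}\label{E:R}
R(H_r,\ell)=\frac{V(r)-V((r-\ell)_+)}{V'(r)} .
\end{equation}
The function $R(\cdot,\infty)$ is smooth with positive derivative. It equals $v/\cI(v)$ at $H_{r_v}$ and $(1-v)/\cI(v)$ at $-H_{r_v}=H_{\pi-r_v}$. So \eqref{E:HK1} and \eqref{E:HK2} imply $|H-H_{r_v}|\le C\eta$. We insert this back into the two inequalities and use \eqref{E:R} and $V(r)\ge cr^N$. With $\xi:=C\eta^{1/N}$, the result is
\[
b-t_*\ge r_v-\xi,\qquad a+t_1\ge\pi-r_v-\xi .
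\]

\smallskip
{\bf Step 4.} \emph{The ball.}
Let $x$ and $y$ be a maximum and a minimum point of $u$. Since $t_1<0<t_*$, Theorem \ref{T:needle}(1) gives
\[
\sfd(x,y)\ge a+b\ge\pi-2\xi,\qquad B_{r_v-\xi}(x)\subset\{u>s_*\}.
\]
The ball $B_{r_v}(x)$ is disjoint from $B_{\pi-r_v-2\xi}(y)$. By \eqref{E:BG}, both $B_{r_v}(x)$ and $\{u>s_*\}$ thus have measure at most $v+C\xi$, and both contain $B_{r_v-\xi}(x)$, which has measure at least $v-C\xi$. Their symmetric difference therefore has measure at most $C\xi$.

Finally, $\Theta(u)=\chi_{\{u>s_*\}}$ outside $\{\delta\le u\le1-\delta\}$, and the measure of this set tends to $0$ with $\ve$. So \eqref{E:close} gives $\mm(E\triangle\{u>s_*\})\le C\delta/\eta$. This proves \eqref{E:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rigid}]
Suppose $\sfd(x,y)=\pi$. The balls $B_r(x)$ and $B_{\pi-r}(y)$ are disjoint, so \eqref{E:BG} forces $\mm(B_r(x))=V(r)$ for all $r\in(0,\pi)$. Hence $\mm^+(B_{r_v}(x))\le V'(r_v)=\cI(v)$, and this ball is optimal. Conversely, if the infimum equals $\cI(v)$, then $\diam X=\pi$ by Theorem \ref{T:quant}(a).

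Let now $\PP(E)=\cI(v)$. Apply \eqref{E:goal} with $\eta=\delta^{N/(N+1)}$ and let $\delta\to0$. Along a subsequence, the points obtained converge to points $x,y$ with $\sfd(x,y)=\pi$. Spheres centered at $x$ are null by the first part of the proof. So $E=B_{r_v}(x)$ up to a null set.
\end{proof}

\subsection{The optimal exponent in essentially non-branching spaces}

\begin{proof}[Proof of Theorem \ref{T:quant}(b)]
We apply the localization theorem \cite[Theorem 5.1 and its proof]{CM1} to $\chi_E-v$. It provides a $1$-Lipschitz function $\f$ and a disintegration $\mm=\int\mm_q\,\qq(dq)$ along disjoint geodesics, with the following properties. The closure of the geodesic indexed by $q$ is parametrized by arc length on $[0,D_q]$, runs from a point $S_q$ to a point $N_q$, and satisfies $\f(S_q)-\f(N_q)=D_q$. The probability measure $\mm_q$ has a $\CD(N-1,N)$ density $h_q$, and $\mm_q(E)=v$. Finally, there is a plan from $\chi_E\mm/v$ to $\chi_{X\setminus E}\,\mm/(1-v)$ that moves mass forward along these geodesics.

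Write $\cI(v)+\delta_q$ for the perimeter of $E$ in the geodesic indexed by $q$. Then $\delta_q\ge0$, and $\int\delta_q\,d\qq\le\delta$ by Fatou's lemma. Part (a), applied to each geodesic, gives $\pi-D_q\le C\delta_q^{1/N}$.

\smallskip
{\bf Step 1.} \emph{On each geodesic, $E$ is close to an initial segment.}
Use the coordinate $\theta=\mm_q([0,t])\in(0,1)$. In it, $E$ becomes a locally finite union of intervals $E'$ with $|E'|=v$. Since $h_q(t)\ge\cI(\theta)$, its boundary points $\theta_j\in(0,1)$ satisfy $\sum_j\cI(\theta_j)\le\cI(v)+\delta_q$. Put
\[
\Phi(\theta):=\frac{|E'\cap(0,\theta)|}v-\frac{|(0,\theta)\setminus E'|}{1-v},\qquad\bar\Phi(\theta):=\min\Big\{\frac\theta v,\frac{1-\theta}{1-v}\Big\}.
\]
Then $\Phi\le\bar\Phi$. Moreover $\Phi\ge0$ for a.e.\ $q$, because mass moves forward. Therefore $1=\int_{E'}\Phi'\le\sum_j\Phi(\theta_j)$, and some $\theta=\theta_j$ satisfies
\[
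\cI(\theta)\le(\cI(v)+\delta_q)\,\Phi(\theta).
\]
Strict concavity of $\cI$ gives $\cI(\theta)\ge(\cI(v)+c|\theta-v|)\,\bar\Phi(\theta)$. It follows that $|\theta-v|\le C\delta_q$ and $\Phi(\theta)\ge1-C\delta_q$. Hence $|E'\triangle(0,v)|\le C\delta_q$.

\smallskip
{\bf Step 2.} \emph{The initial points are close to each other.}
This step follows \cite{CMM}. Fix $\bar q$ with $\delta_{\bar q}\le\delta$. Put $x:=S_{\bar q}$ and
\[
\xi:=2\pi-D_q-D_{\bar q}\le C\big(\delta_q^{1/N}+\delta^{1/N}\big).
\]
We may suppose $\xi$ and $\delta_q$ small, since the final estimate below is trivial otherwise. As $\f$ is $1$-Lipschitz, $D_q+D_{\bar q}\le\sfd(S_q,N_{\bar q})+\pi$. So both $S_q$ and $x$ are at distance at least $\pi-\xi$ from $N_{\bar q}$.

Let $2r:=\sfd(S_q,x)$. The balls $B_r(S_q)$, $B_r(x)$ and $B_{\pi-\xi-r}(N_{\bar q})$ are disjoint. If $r>0$, \eqref{E:BG} gives
\[
2V(r)\le V(r+\xi)\le(1+\xi/r)^NV(r),
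\]
so $r\le C\xi$. Hence the trace of $B_{r_v}(x)$ on the geodesic lies between $[0,r_v-C\xi)$ and $[0,r_v+C\xi]$.

Applying \eqref{E:BG} on the geodesic, from both ends, gives $V(t)\le\mm_q([0,t])\le V(t+\pi-D_q)$. Together with Step 1 this yields
\[
\mm_q(E\triangle B_{r_v}(x))\le C\big(\delta_q^{1/N}+\delta^{1/N}\big).
\]
Integration in $q$ and Jensen's inequality prove (b).

\smallskip
{\bf Step 3.} \emph{Optimality.}
For small $\xi>0$, take $X=[\xi,\pi]$ with probability density proportional to $\sin^{N-1}$. Let $E=[\xi,r]$ have measure $v$. Then $r=r_v+O(\xi^N)$ and $\PP(E)=\cI(v)+O(\xi^N)$. Every ball of radius $r_v$ centered in $X$ contains an interval of length at least $\xi/2$ to the right of $r$. So it differs from $E$ by a set of measure at least $c\xi$, and no exponent larger than $1/N$ is possible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADG} L.~Ambrosio, S.~Di Marino and N.~Gigli, Perimeter as relaxed Minkowski content in metric measure spaces, {\em Nonlinear Anal.} {\bf153} (2017).

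\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e, Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below, {\em Invent. Math.} {\bf195} (2014).

\bibitem{AM} L.~Ambrosio and A.~Mondino, Gaussian-type isoperimetric inequalities in $\RCD(K,\infty)$ probability spaces for positive $K$, {\em Rend. Lincei Mat. Appl.} {\bf27} (2016).

\bibitem{BS} K.~Bacher and K.-T.~Sturm, Localization and tensorization properties of the curvature-dimension condition for metric measure spaces, {\em J. Funct. Anal.} {\bf259} (2010).

\bibitem{BL} D.~Bakry and M.~Ledoux, L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, {\em Invent. Math.} {\bf123} (1996).

\bibitem{BQ} D.~Bakry and Z.~Qian, Some new results on eigenvectors via dimension, diameter, and Ricci curvature, {\em Adv. Math.} {\bf155} (2000).

\bibitem{BK} Z.~M.~Balogh and A.~Krist\'aly, Sharp isoperimetric and Sobolev inequalities in spaces with nonnegative Ricci curvature, {\em Math. Ann.} {\bf385} (2023).

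\bibitem{CMM} F.~Cavalletti, F.~Maggi and A.~Mondino, Quantitative isoperimetry \`a la Levy--Gromov, {\em Comm. Pure Appl. Math.} {\bf72} (2019).

\bibitem{CM1} F.~Cavalletti and A.~Mondino, Sharp and rigid isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds, {\em Invent. Math.} {\bf208} (2017); arXiv:1502.06465.

\bibitem{CM2} F.~Cavalletti and A.~Mondino, Sharp geometric and functional inequalities in metric measure spaces with lower Ricci curvature bounds, {\em Geom. Topol.} {\bf21} (2017).

\bibitem{CM3} F.~Cavalletti and A.~Mondino, Isoperimetric inequalities for finite perimeter sets under lower Ricci curvature bounds, arXiv:1610.05044.

\bibitem{CL} M.~Cicalese and G.~P.~Leonardi, A selection principle for the sharp quantitative isoperimetric inequality, {\em Arch. Ration. Mech. Anal.} {\bf206} (2012).

\bibitem{CIL} M.~G.~Crandall, H.~Ishii and P.-L.~Lions, User's guide to viscosity solutions of second order partial differential equations, {\em Bull. Amer. Math. Soc.} {\bf27} (1992).

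\bibitem{FV} M.~Fathi and I.~Y.~Violo, Quantitative stability in distribution for the Sobolev inequality under curvature dimension condition, arXiv:2607.05304.

\bibitem{G1} N.~Gigli, On the differential structure of metric measure spaces and applications, {\em Mem. Amer. Math. Soc.} {\bf236} (2015).

\bibitem{G2} N.~Gigli, Nonsmooth differential geometry, {\em Mem. Amer. Math. Soc.} {\bf251} (2018).

\bibitem{Gro} M.~Gromov, {\em Metric structures for Riemannian and non-Riemannian spaces}, Appendix C, Birkh\"auser (2007).

\bibitem{Han} B.-X.~Han, Sharp and rigid isoperimetric inequalities in metric measure spaces with non-negative Ricci curvature, preprint, cvgmt paper 6807.

\bibitem{Kl} B.~Klartag, Needle decompositions in Riemannian geometry, {\em Mem. Amer. Math. Soc.} {\bf249} (2017).

\bibitem{Kr} P.~Kr\"oger, On the spectral gap for compact manifolds, {\em J. Differential Geom.} {\bf36} (1992).

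\bibitem{LMS} M.~Liero, A.~Mielke and G.~Savar\'e, Optimal entropy-transport problems and a new Hellinger--Kantorovich distance between positive measures, {\em Invent. Math.} {\bf211} (2018).

\bibitem{Lis} S.~Lisini, Characterization of absolutely continuous curves in Wasserstein spaces, {\em Calc. Var. Partial Differential Equations} {\bf28} (2007).

\bibitem{LV} J.~Lott and C.~Villani, Ricci curvature for metric-measure spaces via optimal transport, {\em Ann. of Math.} {\bf169} (2009).

\bibitem{Mag} M.~Magnabosco, Example of a highly branching CD space, {\em J. Geom. Anal.} {\bf32} (2022).

\bibitem{Mil} E.~Milman, Sharp isoperimetric inequalities and model spaces for the curvature-dimension-diameter condition, {\em J. Eur. Math. Soc.} {\bf17} (2015).

\bibitem{Mod} L.~Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, {\em Comm. Pure Appl. Math.} {\bf38} (1985).

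\bibitem{MM} L.~Modica and S.~Mortola, Un esempio di $\Gamma^-$-convergenza, {\em Boll. Un. Mat. Ital. B} {\bf14} (1977).

\bibitem{MS} A.~Mondino and D.~Semola, Weak Laplacian bounds and minimal boundaries in non-smooth spaces with Ricci curvature lower bounds, arXiv:2107.12344.

\bibitem{Oh} S.~Ohta, A semigroup approach to Finsler geometry: Bakry--Ledoux's isoperimetric inequality, arXiv:1602.00390.

\bibitem{Pet} A.~Petrunin, Harmonic functions on Alexandrov spaces and their applications, {\em Electron. Res. Announc. Amer. Math. Soc.} {\bf9} (2003).

\bibitem{Ra} T.~Rajala, Failure of the local-to-global property for $\CD(K,N)$ spaces, {\em Ann. Sc. Norm. Super. Pisa Cl. Sci.} {\bf16} (2016).

\bibitem{St} K.-T.~Sturm, On the geometry of metric measure spaces I, II, {\em Acta Math.} {\bf196} (2006).

\end{thebibliography}
\end{document}
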